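\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\T}{\mathbb T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\crad}{crad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Large-data uniqueness of the steady 2D Couette flow\\ in a no-slip channel at high Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider steady states and traveling waves of the 2D Navier-Stokes equations in a periodic channel whose no-slip walls move with speeds $\pm1$. Whether any exist besides the Couette flow is a long-standing question. We prove that there is a universal $\gamma>0$ such that, for all small viscosities $\nu$, every other steady state exerts on the walls more than $\nu^{-\gamma}$ times the laminar friction. Thus the Couette flow is the only steady state in an $H^1$ ball whose radius tends to \emph{infinity} as $\nu\to0$. To our knowledge, uniqueness at high Reynolds number was previously known only in neighborhoods that shrink with $\nu$. The same conclusion holds for all traveling waves whose speed is not within $\nu^\gamma$ of the speed of a wall. Nothing is assumed about the streamline pattern or the boundary layers. The main step is to prove, by potential theory, that the boundary layers of such a solution cannot separate.
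\end{abstract}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

This paper concerns the 2D Navier-Stokes equations in the channel $\Omega=\T\times(-1,1)$, with $\T=\mathbb R/L\mathbb Z$, driven by the motion of the walls:
\begin{equation}\label{eq:NS}
\left\{
\begin{array}{l}
\partial_t v+v\cdot\nabla v+\nabla p=\nu\Delta v,\\
\nabla\cdot v=0,\\
v|_{y=\pm1}=(\pm1,0).
\end{array}
\right.
\end{equation}
Both $v$ and $p$ are periodic in $x$, so no mean pressure gradient is applied. The laminar solution is the Couette flow $v=(y,0)$.

Very close to the Couette flow, the dynamics are well understood. Romanov \cite{Romanov} proved spectral stability for every $\nu>0$. Chen, Li, Wei and Zhang \cite{CLWZ} and Bedrossian and He \cite{BH} established inviscid damping and enhanced dissipation for the linearized equations. The latter work also shows that the vorticity created at the walls stays exponentially localized in a thin layer. In \cite{CLWZ} the linear estimates are used to prove that perturbations of size $o(\nu^{1/2})$ in $H^2$ decay. Larger perturbations create a boundary layer whose own Reynolds number is large. This layer can be unstable \cite{BGMZ}, and the linear theory no longer applies.

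For larger data the basic question is whether \eqref{eq:NS} can sustain any motion other than the laminar one. If the no-slip condition is replaced by prescribing the laminar vorticity on the walls, the answer is no, because the enstrophy of a perturbation decreases. With no-slip walls the question is open, even for steady states. Global stability has been verified only for Reynolds numbers slightly above the classical energy threshold \cite{FGC,DCG}. Non-laminar steady states were reported numerically in \cite{CE}, but later computations did not reproduce them \cite{Rincon,ENR}. Simulations up to Reynolds number $10^6$ return to the Couette flow \cite{FV}.

Any explanation has to use both the dimension and the viscosity. In 3D, non-laminar steady states were computed by Nagata \cite{Nagata} and have recently been proved to exist for all small $\nu$ \cite{3D}. Computations indicate that the friction of the so-called lower branch states stays within a bounded factor of the laminar value as $\nu\to0$ \cite{WGW}. For the 2D Euler equations, there are non-parallel steady states and traveling waves arbitrarily close to the Couette flow \cite{LZ,CL}.

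For steady 2D flows with small viscosity, the classical guide is the Prandtl-Batchelor principle that vorticity is constant inside closed streamlines \cite{Batchelor,Wood}. Flows of this type with attached boundary layers have been constructed in the channel \cite{FPZ,JT}. Gui, Xie and Xu \cite{GXX} classified the classical Euler flows in a periodic strip that arise as vanishing viscosity limits. These works construct particular solutions or identify a limit. They do not show that a given viscous solution is laminar.

\subsection{Main results}

A \emph{traveling wave} with speed $c\in\mathbb R$ is a smooth solution of \eqref{eq:NS} whose velocity and pressure depend only on $(x-ct,y)$. Steady states are the case $c=0$. We measure the size of a wave by its mean wall friction, divided by the friction of the Couette flow:
\begin{equation}\label{def:F}
\cF:=\frac1L\int_\T\partial_yv_1(t,x,\pm1)\,dx=\frac1{2L}\norm{\nabla v}_{L^2}^2=1+\frac1{2L}\norm{\nabla\big(v-(y,0)\big)}_{L^2}^2 .
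\end{equation}
The two walls give the same value by the momentum balance, and the middle equality is the energy identity.

\begin{theorem}[Friction gap]\label{thm:main}
There are universal constants $\gamma>0$ and $\nu_0>0$ such that the following holds for $0<\nu\le\nu_0$ and $0<L\le\nu^{-\gamma}$.
\begin{itemize}
\item[(i)] Every steady state of \eqref{eq:NS} other than the Couette flow satisfies
\[
\cF>\nu^{-\gamma}.
\]
\item[(ii)] The same is true of every traveling wave, other than the Couette flow, whose speed satisfies $\min(\abs{c-1},\abs{c+1})\ge\nu^\gamma$.
\end{itemize}
\end{theorem}

By \eqref{def:F}, this is a uniqueness theorem in a large ball of the energy space.

\begin{corollary}[No lower branch in 2D]\label{cor}
Fix $L>0$. For all sufficiently small $\nu$, the Couette flow is the only steady state with $\norm{\nabla v}_{L^2}^2\le2L\nu^{-\gamma}$. If $v^\nu$ is any family of traveling waves that is bounded in $H^1$ and whose speeds stay away from $\pm1$, then $v^\nu=(y,0)$ for all sufficiently small $\nu$.
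\end{corollary}

\begin{remark}
The stability theorem of \cite{CLWZ} gives uniqueness in an $H^2$ ball of radius of order $\nu^{1/2}$. A local uniqueness theorem for a class of parallel flows in the infinite channel is proved in \cite{GGKRS}. The ball in Corollary \ref{cor} is far outside the reach of linearization. It contains divergence-free fields with large velocity, with flow reversal next to the walls, and with an unbounded number of eddies of arbitrarily small size.
\end{remark}

\begin{remark}
Theorem \ref{thm:main} does not settle the global stability problem. It says nothing about general time-dependent solutions, or about waves that move almost with one of the walls. It also does not exclude steady states with very large friction. The exponent $\gamma$ is effective but small. For comparison, a Prandtl layer carrying a slip of order one has $\cF$ of order $\nu^{-1/2}$, and the general upper bound is $\cF\lesssim\nu^{-1}$ \cite{DC}.
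\end{remark}

\begin{remark}
The proof shows that the vorticity of the wave is constant, up to an exponentially small error, outside two thin wall layers. This is a nonlinear, large-data counterpart, for waves, of the localization of the boundary corrector in \cite{BH}. No resolvent estimate or property of the Airy functions is used.
\end{remark}

\subsection{Notation and conventions}

We write $f\lesssim g$ if $f\le Cg$ for a universal constant $C$. The average of $f$ in $x$ is $\overline f(y)$, arclength is $d\sigma$, and $\osc_Ef=\sup_Ef-\inf_Ef$. The disc of radius $r$ centered at $z$ is $B_r(z)$. We abbreviate $B_r=B_r(0)$, and $B_r^\pm$ are its upper and lower halves. For a bounded simply connected domain $D\ni z_0$, the conformal radius is $\crad(D,z_0)=\abs{f'(0)}$, where $f:B_1\to D$ is a conformal bijection with $f(0)=z_0$. We identify $\mathbb R^2$ with $\mathbb C$ when convenient.

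\section{Outline and reduction to three lemmas}\label{sec:outline}

This section states the main lemmas and deduces Theorem \ref{thm:main} from them. The lemmas are proved in Sections \ref{sec:PB}--\ref{sec:rigid}.

\subsection{Formulation in the frame of the wave}

In the frame moving with the wave, $u=v-(c,0)$ solves
\begin{equation}\label{eq:steady}
u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad\nabla\cdot u=0,\qquad u|_{y=\pm1}=(V_\pm,0),
\end{equation}
with $V_\pm=\pm1-c$. We allow arbitrary wall speeds $V_\pm$, and set
\[
S=\tfrac12(V_+-V_-),\qquad U=\big(Sy+\tfrac12(V_++V_-),\,0\big),\qquad\widetilde u=u-U,\qquad m=\norm{\nabla\widetilde u}_{L^2}.
\]

\begin{theorem}\label{thm:steady}
There are universal $\gamma_0,\nu_0>0$ with the following property. Let $0<\nu\le\nu_0$ and $\Lambda=\nu^{-\gamma_0}$. If $(u,p)$ is a smooth periodic solution of \eqref{eq:steady} and
\begin{equation}\label{hyp}
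1\le L\le\Lambda,\qquad\Lambda^{-1}\le\abs{V_\pm}\le\Lambda,\qquad\norm{\nabla u}_{L^2}\le\Lambda,
\end{equation}
then $u=U$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\gamma=\gamma_0/2$, decrease $\nu_0$ if necessary, and suppose $\cF\le\nu^{-\gamma}$. If $L<1$, replace $L$ by a multiple of it in $[1,2)$. This does not change $\cF$. By \eqref{def:F}, $\norm{\nabla u}_{L^2}\le2\nu^{-\gamma}\le\Lambda$. If $\abs c\le2$, then \eqref{hyp} holds. If $\abs c>2$, then $(u/\abs c,p/c^2)$ solves \eqref{eq:steady} with the smaller viscosity $\nu/\abs c$ and wall speeds of modulus between $1/2$ and $3/2$, so \eqref{hyp} holds for the rescaled solution. In both cases $u=U$.
\end{proof}

From now on, $f\lessapprox g$ means $f\le\Lambda^Cg$ with $C$ universal and \emph{independent of $\gamma_0$}. We choose $\gamma_0$ small and then $\nu_0$ small. Only finitely many exponents $C$ occur, so $f\lessapprox g$ implies $f\le\nu^{-0.001}g$. We may also assume that $\Lambda$ exceeds $\log(1/\nu)$ and any given universal constant.

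Write $u=(\partial_y\psi,-\partial_x\psi)$. The streamfunction $\psi$ is periodic and takes constant values $\psi_\pm$ on the walls. The vorticity $\omega=\Delta\psi$ and the Bernoulli function $\Phi=p+\frac12\abs u^2$ satisfy
\begin{align}
u\cdot\nabla\omega&=\nu\Delta\omega,\label{eq:vort}\\
\nabla\Phi&=\omega\nabla\psi+\nu\,(\partial_y\omega,-\partial_x\omega).\label{eq:Bern}
\end{align}
In particular $\omega$ obeys the maximum and minimum principles. Note that $m=\norm{\omega-S}_{L^2}\le\norm{\nabla u}_{L^2}$. The following crude bounds are proved in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:apriori}
Under \eqref{hyp}, we have $\norm u_{L^\infty}\lessapprox1$ and $\osc_\Omega\omega\le\nu^{-3}m$.
\end{lemma}

\subsection{The proof of Theorem \ref{thm:steady}}

\noindent\textbf{Step 1: Homogenization of the vorticity.}\\
We measure distance from the walls by the flux. Define
\[
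\delta=\min\big(\abs{\psi-\psi_+},\abs{\psi-\psi_-}\big),\qquad\Gamma=\norm\omega_{L^1}+L\big(\abs{V_+}+\abs{V_-}\big).
\]
For $s>0$, let $Z_s$ be the union of the connected components of $\set{\delta\le s}\subset\overline\Omega$ that contain a wall. This set consists of the boundary layers together with any shear layers that separate from them. At this stage it could extend across the whole channel.

\begin{lemma}[Homogenization]\label{lem:PB}
For every $s>0$ and every component $G$ of $\Omega\setminus Z_s$,
\[
\osc_G\omega\le2\cdot2^{-s/(240\sqrt{\nu\Gamma})}\osc_\Omega\omega .
\]
\end{lemma}

This is the Prandtl-Batchelor principle, in a quantitative form that requires no information on the streamlines. The proof uses the monotonicity of $\Phi-\omega\psi$ along level curves of $\omega$, an idea due to Amick \cite{Amick} and developed in \cite{KPR} for exterior flows.

\medskip
\noindent\textbf{Step 2: Attachment of the boundary layers.}\\
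The main difficulty is to show that $Z_s$ stays near the walls. The $L^2$ norm of $\nabla u$ is scale invariant, so by itself it allows eddies of every size to sit on a wall. However, the stream that runs along the wall has almost constant vorticity by Step 1, and the no-slip condition gives Cauchy data for it. The next lemma says that such a stream cannot be blocked or lifted off the wall. We state it in coordinates in which the wall is $\set{y=0}$.

\begin{lemma}[Attachment]\label{lem:attach}
There are universal constants $A,K_0\ge2$ with the following property. Let $L\ge1$, $K\ge K_0$, $0<R\le K^{-A}$ and $0<h\le K^{-A}R$. Let $\Sigma=\T\times(0,R)$, and suppose that $\phi\in C^\infty(\overline\Sigma)$ satisfies:
\begin{itemize}
\item[(a)] $\phi=0$ and $\partial_y\phi=1$ on $\set{y=0}$;
\item[(b)] $\norm{\nabla\phi}_{L^\infty(\Sigma)}\le K$ and $\norm{\nabla^2\phi}_{L^2(\Sigma)}\le K$;
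\item[(c)] the oscillation of $\Delta\phi$ on each component of $\Sigma\cap\set{\phi>h}$ is at most $1$;
\item[(d)] $\sup_D\abs{\Delta\phi}=\sup_{\partial D}\abs{\Delta\phi}$ for every domain $D\subset\Sigma$.
\end{itemize}
Then $\phi>h$ on an entire horizontal circle $\T\times\set{y_*}$ with $0<y_*<R$.
\end{lemma}

The point of the lemma is that the dependence on $K$ is polynomial. Analytic continuation up to the unknown boundary of the stream would lose a factor exponential in $K$. We avoid this loss by using the positivity of $\phi-h$ to compute the conformal radius of the stream.

\medskip
\noindent\textbf{Step 3: Rigidity of thin layers.}\\
Once the vorticity is confined to layers much thinner than $\nu^{1/3}$, the two walls interact too weakly to pay for the dissipation.

\begin{lemma}[Rigidity]\label{lem:rigid}
Assume \eqref{hyp} and let $a=\nu^{0.37}$. If the oscillation of $\omega$ on $\set{\abs y\le1-a}$ is at most $\nu^{10}m$, then $m=0$.
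\end{lemma}

\noindent\textbf{Step 4: Conclusion.}\\
Let $q=\abs{\psi_+-\psi_-}$. Choose
\[
(s,R)=(\nu^{0.49},\nu^{0.44})\qquad\text{or}\qquad(s,R)=(\nu^{0.42},\nu^{0.37}),
\]
in such a way that $q\notin[s,\nu^{-0.005}R]$. This is possible because the two intervals are disjoint. Since $\Gamma\lessapprox1$, we have $s/\sqrt{\nu\Gamma}\ge\nu^{-0.009}$. Lemmas \ref{lem:apriori} and \ref{lem:PB} therefore give
\begin{equation}\label{ineq:osc}
\osc_G\omega\le\nu^{10}m\qquad\text{for every component $G$ of $\Omega\setminus Z_s$.}
\end{equation}

Near the lower wall, set
\[
\phi(x,y)=\frac{\psi(x,y-1)-\psi_-}{V_-},\qquad h=\frac{2s}{\abs{V_-}} .
\]
We claim that, within distance $R$ of this wall, $\phi>h$ implies $\delta>s$. Indeed, $\phi>h$ gives $\abs{\psi-\psi_-}>2s$, which suffices if $q<s$. If instead $q>\nu^{-0.005}R$, then $\abs{\psi-\psi_-}\le R\norm u_{L^\infty}\le q/2$, and so $\abs{\psi-\psi_+}\ge q/2>s$.

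It follows that each component of $\Sigma\cap\set{\phi>h}$ lies in a single component of $\Omega\setminus Z_s$. Thus (c) follows from \eqref{ineq:osc}. Condition (a) is the no-slip condition, (d) follows from \eqref{eq:vort}, and (b) holds with $K=\Lambda^C$ for a universal $C$. Since $R\le\nu^{0.37}$ and $h/R\le2\Lambda\nu^{0.05}$, the conditions on $R$ and $h$ hold if $\gamma_0$ is small enough.

Lemma \ref{lem:attach} now gives a horizontal circle, within distance $R\le a$ of the lower wall, on which $\delta>s$. The same argument applies to the upper wall. The components of $Z_s$ cannot cross these circles. Hence the connected set $\set{\abs y\le1-a}$ lies in one component of $\Omega\setminus Z_s$. By \eqref{ineq:osc} and Lemma \ref{lem:rigid}, $m=0$. This proves Theorem \ref{thm:steady}. \qed

\section{Homogenization of the vorticity}\label{sec:PB}

In this section we prove Lemma \ref{lem:PB}. The sets $Z_s$ are compact and increase with $s$. Each has at most two components and contains a neighborhood of the walls, and $\delta=s$ on $\Omega\cap\partial Z_s$.

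For a regular value $t\ne\psi_\pm$ of $\psi$, integrating $\omega=\Delta\psi$ over $\set{\psi>t}$ gives $\int_{\set{\psi=t}}\abs{\nabla\psi}\,d\sigma\le\Gamma$. By the coarea formula,
\begin{equation}\label{ineq:band}
\int_{\set{\delta\in I}}\abs{\nabla\psi}^2\le4\Gamma\abs I\qquad\text{for every interval }I\subset(0,\infty).
\end{equation}

Let $\eta=60\sqrt{\nu\Gamma}$. Fix $s>0$, a component $G$ of $\Omega\setminus Z_s$, and a component $G'\subset G$ of $\Omega\setminus Z_{s+4\eta}$. Write $\cO=\osc_G\omega$ and $\cO'=\osc_{G'}\omega$. It suffices to prove
\begin{equation}\label{ineq:half}
\cO'\le\cO/2,
\end{equation}
since the lemma then follows by iteration. Suppose that \eqref{ineq:half} fails.

\medskip
\noindent\textbf{Step 1: An energy estimate.}\\
Let $\widetilde G=G\setminus Z_{s+\eta}$. Define
\[
\chi=1\ \text{ on }\widetilde G,\qquad\chi=\eta^{-1}(\delta-s)_+\ \text{ on }G\cap Z_{s+\eta},\qquad\chi=0\ \text{ outside }G .
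\]
A neighborhood of $\partial G$ is contained in $Z_{s+\eta}$, and $\delta=s$ on $\partial G$, so the three definitions match. Thus $\chi$ is Lipschitz with compact support in $\Omega$. Almost everywhere, $u\cdot\nabla\chi=0$ and $\abs{\nabla\chi}\le\eta^{-1}\abs{\nabla\psi}\mathbf 1_{\set{s<\delta<s+\eta}}$.

Multiply \eqref{eq:vort} by $\chi^2(\omega-b)$, where $b$ is any value of $\omega$ on $G$. The transport term integrates to zero, and \eqref{ineq:band} gives
\begin{equation}\label{ineq:E}
E:=\int_{\widetilde G}\abs{\nabla\omega}^2\le4\cO^2\int_\Omega\abs{\nabla\chi}^2\le\frac{16\,\cO^2\Gamma}\eta .
\end{equation}

\noindent\textbf{Step 2: Streamlines on which $\Phi$ is almost constant.}\\
For almost every $s'>0$, the set $\set{\delta=s'}$ is a finite union of disjoint smooth closed streamlines, near which $\delta$ is smooth with nonzero gradient. We call such $s'$ regular. If $\abs I=\eta$, then \eqref{ineq:band} and \eqref{ineq:E} imply
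\[
\int_I\int_{\set{\delta=s'}\cap\widetilde G}\abs{\nabla\omega}\,d\sigma\,ds'\le(4\Gamma\eta E)^{1/2}\le8\,\cO\Gamma .
\]
Choose regular values $s_1\in(s+\eta,s+2\eta)$ and $s_2\in(s+3\eta,s+4\eta)$ for which the inner integral is at most $16\,\cO\Gamma/\eta$. Let $G_i$ be the component of $\Omega\setminus Z_{s_i}$ containing $G'$. Then $G'\subset G_2\subset G_1$ and $\overline{G_1}\subset\widetilde G$.

The boundary of $G_i$ is a union of closed streamlines in $\set{\delta=s_i}$. Each of them separates the annulus $\Omega$ and cuts off from $G_i$ a component of $Z_{s_i}$. Different curves cut off different components. Hence $\partial G_i$ consists of \emph{at most two} curves. Along a streamline, \eqref{eq:Bern} bounds the derivative of $\Phi$ by $\nu\abs{\nabla\omega}$. Therefore
\begin{equation}\label{ineq:oscPhi}
\osc_{\mathcal C}\Phi\le\frac{16\,\nu\,\cO\Gamma}\eta\qquad\text{for each boundary curve $\mathcal C$ of $G_1$ or $G_2$.}
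\end{equation}

\noindent\textbf{Step 3: Level curves of the vorticity.}\\
The set $\omega(G')$ is an interval of length $\cO'$. By Sard's theorem and the coarea formula, it contains a set of measure at least $\cO'/2$ of regular values $\lambda$ of $\omega$ with
\[
\int_{\set{\omega=\lambda}\cap G_1}\abs{\nabla\omega}\,d\sigma\le\frac{2E}{\cO'} .
\]
For such $\lambda$, take a component of $\set{\omega=\lambda}$ that meets $G'$. By \eqref{eq:Bern}, the derivative of $\Phi-\lambda\psi$ along this curve, suitably oriented, equals $\nu\abs{\nabla\omega}>0$. Both $\Phi$ and $\psi$ are single valued on $\Omega$, so the curve is not closed. (Here we use the periodicity of the pressure.) It must therefore leave $G_1$. Up to its first exit, it contains an arc from a point $z_2$ on a boundary curve $\mathcal C_2$ of $G_2$ to a point $z_1$ on a boundary curve $\mathcal C_1$ of $G_1$. If $t_i$ denotes the value of $\psi$ on $\mathcal C_i$, then
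\begin{equation}\label{ineq:arc}
\abs{\Phi(z_1)-\Phi(z_2)-\lambda(t_1-t_2)}\le\frac{2\nu E}{\cO'},\qquad\abs{t_1-t_2}\ge s_2-s_1\ge\eta .
\end{equation}

There are at most four pairs $(\mathcal C_1,\mathcal C_2)$. Hence two values $\lambda,\lambda'$ with $\abs{\lambda-\lambda'}\ge\cO'/9$ share the same pair. Subtract the two estimates \eqref{ineq:arc} and use \eqref{ineq:oscPhi}, \eqref{ineq:E} and $\cO'>\cO/2$. This gives
\[
\frac{\cO\eta}{18}\le\frac{4\nu E}{\cO'}+\frac{32\,\nu\,\cO\Gamma}\eta\le\frac{160\,\nu\,\cO\Gamma}\eta .
\]
Since $\cO\ge\cO'>0$, we get $\eta^2\le2880\,\nu\Gamma$, contrary to the choice of $\eta$. This proves \eqref{ineq:half} and Lemma \ref{lem:PB}. \qed

\section{Attachment of the boundary layers}\label{sec:attach}

In this section we prove Lemma \ref{lem:attach}.

\subsection{A lower bound for the conformal radius}

For a positive harmonic function $g$ on a simply connected domain $D$, Harnack's inequality gives $\crad(D,z_0)\abs{\nabla g(z_0)}\le2g(z_0)$. Equality holds when $g$ is a Poisson kernel. We show that equality almost holds if $D$ lies in a half-plane and $g$ vanishes on all of $\partial D$ except far away. No regularity of $\partial D$ is needed.

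We use the Carleman-Tsuji estimate \cite[Theorem III.67]{Tsuji} in the following form. Let $w$ be continuous and subharmonic on $B_R$, with $0\le w\le1$ and $w=0$ on $B_R^-$. Let $\theta(t)$ be the angular measure of $\set{w>0}\cap\set{\abs z=t}$. Then
\begin{equation}\label{ineq:Tsuji}
w(z)\lesssim\exp\Big(-\pi\int_{2\abs z}^{R/2}\frac{dt}{t\,\theta(t)}\Big)\qquad\text{for }\abs z<R/4 .
\end{equation}

\begin{lemma}\label{lem:crad}
Let $z_0=(0,y_0)$ with $0<y_0\le R/8$, and let $D$ be a simply connected domain with $B_{y_0/2}(z_0)\subset D\subset B_R^+$. Let $g\in C(\overline D)$ be positive and harmonic in $D$, with $g=0$ on $\partial D\cap B_R$. Then
\[
2g(z_0)-\crad(D,z_0)\abs{\nabla g(z_0)}\lesssim\norm g_{L^\infty}\Big(\frac{y_0}R\Big)^2 .
\]
\end{lemma}

\begin{proof}
First, let $w$ be any harmonic function on $D$ with $\abs w\le2g$ and $w(z_0)=0$. We claim that
\begin{equation}\label{ineq:nodal}
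y_0\abs{\nabla w(z_0)}\lesssim\norm g_{L^\infty}(y_0/R)^2 .
\end{equation}
Extended by zero, the positive and negative parts $w_\pm$ are continuous and subharmonic on $B_R$. They are positive on disjoint subsets of $B_R^+$. The corresponding angles satisfy $\theta_++\theta_-\le\pi$, and hence $1/\theta_++1/\theta_-\ge4/\pi$. By \eqref{ineq:Tsuji},
\[
\Big(\sup_{B_{y_0/2}(z_0)}w_+\Big)\Big(\sup_{B_{y_0/2}(z_0)}w_-\Big)\lesssim\norm g_{L^\infty}^2(y_0/R)^4 .
\]
So one of the functions $\pm w$ is bounded above on $B_{y_0/2}(z_0)$ by a number $\varsigma\lesssim\norm g_{L^\infty}(y_0/R)^2$. The nonnegative harmonic function $\varsigma\mp w$ equals $\varsigma$ at $z_0$, so Harnack's gradient estimate gives \eqref{ineq:nodal}.

Now let $f:B_1\to D$ be a conformal bijection with $f(0)=z_0$. Then $g\circ f$ is the Poisson integral of a nonnegative measure $\mu$ on the unit circle, of total mass $g(z_0)$. Let $\xi^*$ be the barycenter of $\mu$. The gradient at the origin of the Poisson integral of a measure is twice its first moment. Therefore
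\[
\crad(D,z_0)\abs{\nabla g(z_0)}=2g(z_0)\abs{\xi^*} .
\]
For $j=1,2$, define $w_j$ on $D$ by letting $w_j\circ f$ be the Poisson integral of $(\xi_j-\xi_j^*)\,d\mu(\xi)$. Then $\abs{w_j}\le2g$ and $w_j(z_0)=0$. Moreover,
\[
\sum_{j=1}^2\partial_j(w_j\circ f)(0)=2\int(\xi-\xi^*)\cdot\xi\,d\mu=2g(z_0)\big(1-\abs{\xi^*}^2\big)\ge2g(z_0)\big(1-\abs{\xi^*}\big).
\]
Since $D$ lies in the upper half-plane, Schwarz's lemma gives $\abs{f'(0)}\le2y_0$. The left-hand side is therefore controlled by \eqref{ineq:nodal}, and the lemma follows.
\end{proof}

\subsection{Clean boxes and propagation along the wall}

For $\ell\le R$, let $Q_\ell(x_0)=(x_0-\ell,x_0+\ell)\times(0,\ell)$. By (a), the function $\phi-y$ has zero Cauchy data on the wall. Apply the embedding $H^2\subset L^\infty$ on squares of side $y$ resting on the wall. This gives a universal $C_0\ge1$ such that, on any such box $Q$,
\[
\abs{\phi-y}\le C_0\,y\norm{\nabla^2\phi}_{L^2(Q)} .
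\]
We call $Q$ \emph{clean} if $\norm{\nabla^2\phi}_{L^2(Q)}\le1/(2C_0)$. On a clean box $\abs{\phi-y}\le y/2$, so $\phi>h$ on the connected set $Q^\circ:=Q\cap\set{y>2h}$.

Since $L\ge1$, there are at least $1/(4R)$ disjoint boxes of size $R$. By (b), one of them, say $Q_*$, satisfies $\norm{\nabla^2\phi}_{L^2(Q_*)}\le2KR^{1/2}$. It is clean if $A$ and $K_0$ are large. Let $\cS$ be the component of $\Sigma\cap\set{\phi>h}$ that contains $Q_*^\circ$. The area of $Q_*^\circ$ is at least $R^2$, so $\abs{\Delta\phi}\le3KR^{-1/2}$ at some point of it. By (c),
\begin{equation}\label{def:kappa}
\abs{\Delta\phi}\le\kappa:=4KR^{-1/2}\quad\text{on }\cS,\qquad\text{and}\qquad\kappa R\le4K^{1-A/2}.
\end{equation}
Define two smaller scales and a rectangle:
\[
\rho=K^{-20}R,\qquad r=K^{-3}\rho,\qquad\cN(x_0)=[x_0-4\rho,x_0+4\rho]\times[r/4,r].
\]

\begin{lemma}\label{lem:step}
Let $A$ and $K_0$ be sufficiently large. If $Q_r(x_0)$ is clean and $Q_r(x_0)^\circ\subset\cS$, then $\cN(x_0)\subset\cS$.
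\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:attach}]
Any box $Q_r(x_0)\subset Q_*$ satisfies the hypotheses of Lemma \ref{lem:step}. Suppose that they hold at some $x_0$. At least $K^3/2$ disjoint boxes of size $r$ stand on the interval $[x_0+\rho,x_0+3\rho]$. By (b), one of them, $Q_r(x_1)$, satisfies $\norm{\nabla^2\phi}_{L^2(Q_r(x_1))}^2\le2/K$, and so it is clean. The set $Q_r(x_1)^\circ$ meets $\cN(x_0)\subset\cS$, and hence is contained in $\cS$. Thus the hypotheses hold at $x_1\in[x_0+\rho,x_0+3\rho]$. After finitely many steps the rectangles $\cN(x_j)$ cover $\T\times\set{r/2}$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:step}}

Take $x_0=0$, and set $y_0=r/4$ and $z_0=(0,y_0)$.

\medskip
\noindent\textbf{Step 1: The stream is very nearly uniform in the clean box.}\\
Let $F=\phi-y$ on $B_r^+$ and $F=0$ on $B_r^-$. By (a), $F\in H^2(B_r)$, and $\abs F\le r$ because the box is clean. We have $\abs{\Delta F}\le\kappa$ where $y>2h$, and $\norm{\Delta F}_{L^2(B_r)}\lesssim1$. By H\"older's inequality,
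\[
\norm{\Delta F}_{L^{4/3}(B_r)}\lesssim\kappa r^{3/2}+(rh)^{1/4}.
\]
Let $F_1$ solve $\Delta F_1=\Delta F$ in $B_r$ with zero boundary values. The Green's function of $B_r$ has $L^4$ norm $\lesssim r^{1/2}$, so
\[
\norm{F_1}_{L^\infty}\lesssim\epsilon r,\qquad\epsilon:=\kappa r+(h/r)^{1/4}\le4K^{1-A/2}+K^{(23-A)/4}.
\]
The function $F-F_1$ is harmonic in $B_r$. Its modulus is $\lesssim r$ on $B_r$ and $\lesssim\epsilon r$ on $B_r^-$. The three balls inequality gives $\abs{F-F_1}\lesssim\epsilon^\vartheta r$ on $B_{r/2}$, for a universal $\vartheta\in(0,1)$. We now fix $A$ so large that, for all large $K$,
\begin{equation}\label{ineq:precise}
\abs{\phi-y}\le K^{-30}r\quad\text{on }B_{r/2}^+,\qquad\kappa R\le K^{-30},\qquad h\le K^{-30}r .
\end{equation}

\noindent\textbf{Step 2: Harmonic replacement.}\\
Let $D_0$ be the component of $\set{\phi>h}\cap B_R^+$ containing $z_0$. Then $B_{y_0/2}(z_0)\subset D_0\subset\cS$. Fill in its holes: let $D$ be the complement of the unbounded component of $\mathbb R^2\setminus D_0$. This is a simply connected domain with
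\[
D_0\subset D\subset B_R^+,\qquad\partial D\subset\partial D_0 .
\]
Consequently $0\le\phi-h\le KR$ on $\partial D$, and $\phi=h$ on $\partial D\cap B_R$. By \eqref{def:kappa} and (d), $\abs{\Delta\phi}\le\kappa$ throughout $D$.

Bounded simply connected planar domains are regular for the Dirichlet problem. Let $g\in C(\overline D)$ be the harmonic function equal to $\phi-h$ on $\partial D$, so that $0\le g\le KR$. Comparison with $\frac\kappa2y(R-y)$ gives
\begin{equation}\label{ineq:repl}
\abs{g-(\phi-h)}\le\kappa Ry\le K^{-30}y\qquad\text{in }D .
\end{equation}
Together with \eqref{ineq:precise}, this shows that $\abs{g-y}\le3K^{-30}r$ on $B_{y_0/2}(z_0)$. Hence $g>0$ in $D$, and
\[
g(z_0)=y_0\big(1+O(K^{-30})\big),\qquad\abs{\nabla g(z_0)}=1+O(K^{-30}).
\]
Since $KR\,(y_0/R)^2\le K^{-22}y_0$, Lemma \ref{lem:crad} yields
\begin{equation}\label{ineq:b}
b:=\frac{\crad(D,z_0)}{2y_0}\ge1-CK^{-22}.
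\end{equation}

\noindent\textbf{Step 3: The stream fills most of the half-plane.}\\
Let $M(z)=(z-z_0)/(z-\overline{z_0})$, which maps the upper half-plane onto $B_1$, and let $f:B_1\to D$ be a conformal bijection with $f(0)=z_0$. Then $M\circ f$ is a univalent self-map of $B_1$ that fixes $0$, and $\abs{(M\circ f)'(0)}=b$. Let $t<1$ be the radius of the largest disc $B_t$ contained in $M(D)$.

We recall Pick's classical argument. After multiplying $M$ by a unimodular constant, we may assume that $-t\notin M(D)$. Composing $M\circ f$ with the Koebe function $\zeta/(1-\zeta)^2$ gives a univalent function that omits $-t/(1+t)^2$. The one-quarter theorem then gives $4t/(1+t)^2\ge b$. By \eqref{ineq:b},
\[
1-t\le2(1-b)^{1/2}\lesssim K^{-11}.
\]
On the other hand, for $z=(x,y)\in\cN(0)$,
\[
1-\abs{M(z)}^2=\frac{4yy_0}{\abs{z-\overline{z_0}}^2}\ge\frac{r^2}{100\rho^2}=\frac{K^{-6}}{100}.
\]
For large $K$ it follows that $t-\abs{M(z)}\gtrsim K^{-6}$. In particular $\cN(0)\subset D$. Harnack's inequality for $g\circ M^{-1}$ on $B_t$ gives $g\gtrsim K^{-6}r$ on $\cN(0)$, so \eqref{ineq:repl} implies that $\phi>h$ there. Finally, $\cN(0)$ is connected and contains $z_0\in\cS$. Therefore $\cN(0)\subset\cS$. \qed

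\section{Rigidity of thin layers}\label{sec:rigid}

In this section we prove Lemma \ref{lem:rigid}. We call $\set{\abs y\le1-a}$ the \emph{core}, and the two remaining strips the \emph{layers}. Let
\[
w=\omega-\overline\omega(0),\qquad T(y)=\overline{u_1u_2}(y)=\overline{\widetilde u_1\widetilde u_2}(y).
\]
By hypothesis $\abs w\le\nu^{10}m$ in the core. Since $\abs{\omega-S}\le m$ at some point of the core, $\abs{\overline\omega(0)-S}\le2m$. Hence $\norm w_{L^2}\lessapprox m$.

Averaging the first component of \eqref{eq:steady} in $x$ shows that $T-\nu\overline\omega$ is constant. Also $T'=\overline{u_2\omega}=\overline{u_2w}$. Therefore
\begin{equation}\label{eq:mean}
\nu\overline w(y)=T(y)-T(0)=\int_0^y\overline{u_2w}\,dy' .
\end{equation}
The energy identity for $\widetilde u$ reads $\nu m^2=-S\int_\Omega\widetilde u_1\widetilde u_2$. By \eqref{eq:mean}, it becomes
\begin{equation}\label{eq:energy}
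m^2=-SL\Big(\frac{2T(0)}\nu+\int_{-1}^1\overline w\,dy\Big).
\end{equation}
We show that both terms on the right are much smaller than $m^2$.

\medskip
\noindent\textbf{Step 1: The stress carried across the core.}\\
Expand in Fourier series in $x$. For $k\ne0$ we have $\psi_k''-k^2\psi_k=w_k$ and $\psi_k(\pm1)=0$. Hence
\[
k\psi_k(0)=-\int_{-1}^1\frac{\sinh k(1-\abs y)}{2\cosh k}\,w_k\,dy,\qquad
\psi_k'(0)=-\int_{-1}^1\operatorname{sgn}(y)\,\frac{\sinh k(1-\abs y)}{2\sinh k}\,w_k\,dy .
\]
Both kernels are bounded in modulus by $1-\abs y$, uniformly in $k$. Splitting the integrals between the layers and the core, we obtain
\begin{equation}\label{ineq:T0}
\abs{T(0)}\le\sum_{k\ne0}\Big(\int_{-1}^1(1-\abs y)\abs{w_k}\,dy\Big)^2\lesssim a^3\norm w_{L^2}^2+\nu^{20}m^2\lessapprox a^3m^2 .
\end{equation}

\noindent\textbf{Step 2: Crude bounds on the mean vorticity.}\\
Since $\widetilde u$ vanishes on the walls, $\abs T\le\overline{\abs{\widetilde u}^2}\le am^2$ in the layers. The two formulas in \eqref{eq:mean}, together with \eqref{ineq:T0}, give
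\begin{equation}\label{ineq:wbar}
\abs{\overline w}\lessapprox\nu^{-1}am^2\quad\text{in the layers},\qquad\abs{\overline w}\lesssim\nu^9m^2\quad\text{in the core}.
\end{equation}
These bounds are quadratic in $m$, but they are not good enough for \eqref{eq:energy}, because $a^2>\nu$.

\medskip
\noindent\textbf{Step 3: The mean slip across a layer.}\\
We gain one more factor of $a$ from a form of the Batchelor-Wood relation \cite{Batchelor,Wood}. Normalize $\psi_-=0$, and let $\Psi(y)$ be the streamfunction of $U$ with $\Psi(-1)=0$. Fix a smooth cutoff $\zeta(y)$ equal to $1$ for $y\le-1/2$ and to $0$ for $y\ge0$.

The function $\frac12\zeta\psi^2$ vanishes on the walls together with its gradient. We multiply $u\cdot\nabla w=\nu\Delta w$ by this function and use $u\cdot\nabla\psi=0$:
\begin{equation}\label{eq:Wood}
\abs{\int_\Omega w\,\Delta\big(\tfrac12\zeta\psi^2\big)}=\frac1{2\nu}\abs{\int_\Omega w\,\zeta'u_2\psi^2}\lessapprox\nu^9m^2 .
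\end{equation}
In the last step we used that $\zeta'$ is supported in the core and that $u_2=\widetilde u_2$.

Write $\Delta(\frac12\zeta\psi^2)=\beta(y)+\varrho$, where $\beta=(\frac12\zeta\Psi^2)''$. Since $\norm{\psi-\Psi}_{H^2}\lesssim m$, Lemma \ref{lem:apriori} gives $\norm\varrho_{L^2(\Omega)}\lessapprox m$. In the lower layer,
\[
\beta=\abs U^2+S\Psi,\qquad\varrho=(u+U)\cdot\widetilde u+\psi\,(\omega-S)+S\,(\psi-\Psi).
\]
On that layer $\abs\psi\lessapprox a$, and by Poincar\'e's inequality the $L^2$ norms of $\widetilde u$ and $\psi-\Psi$ are at most $am$. So the $L^2$ norm of $\varrho$ on the lower layer is $\lessapprox am$. On the upper layer $\varrho=0$, and in the core $\abs w\le\nu^{10}m$. Thus $\abs{\int_\Omega w\varrho}\lessapprox am^2$, and \eqref{eq:Wood} implies
\[
\abs{\int_{-1}^0\overline w\,\beta\,dy}\lessapprox am^2 .
\]
Now $\abs{\beta-V_-^2}\lessapprox a$ in the lower layer, and $\abs\beta\lessapprox1$ everywhere. By \eqref{ineq:wbar} and $\abs{V_-}\ge\Lambda^{-1}$,
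\begin{equation}\label{ineq:slip}
\abs{\int_{-1}^0\overline w\,dy}\lessapprox\Big(a+\frac{a^3}\nu\Big)m^2 .
\end{equation}
The same bound holds for the integral over $(0,1)$, by the same argument at the upper wall.

Finally, insert \eqref{ineq:T0} and \eqref{ineq:slip} into \eqref{eq:energy}. Since $a=\nu^{0.37}$, we find $m^2\lessapprox\nu^{0.11}m^2$. Hence $m=0$. \qed

\appendix
\section{Proof of Lemma \ref{lem:apriori}}\label{sec:app}

The perturbation solves the Stokes system
\[
-\nu\Delta\widetilde u+\nabla p=-f,\qquad\nabla\cdot\widetilde u=0,\qquad\widetilde u|_{y=\pm1}=0,\qquad f=u\cdot\nabla\widetilde u+S\widetilde u_2\,(1,0).
\]
We use the local $L^r$ estimates for this system up to a flat boundary \cite[Chapter IV]{Galdi}, on pieces of the channel of unit length. There are at most $2\Lambda$ pieces. For $r=3/2$ and $r=3$ this gives
\[
\norm{\widetilde u}_{W^{2,r}}\lessapprox\nu^{-1}\norm f_{L^r}+m .
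\]
By \eqref{hyp} and Sobolev embedding, $\norm u_{L^6}\lessapprox1$, so $\norm f_{L^{3/2}}\lessapprox m$. Hence $\norm{\nabla\widetilde u}_{L^6}\lessapprox\nu^{-1}m$. It follows that $\norm f_{L^3}\lessapprox\nu^{-1}m$, and then that $\norm{\widetilde u}_{W^{2,3}}\lessapprox\nu^{-2}m$. Since $W^{2,3}\subset W^{1,\infty}$, we obtain $\osc_\Omega\omega\le\nu^{-3}m$.

We also have $\norm{\widetilde u}_{H^1}\lesssim\Lambda$ and $\norm{\widetilde u}_{H^2}\le\nu^{-3}$. The Brezis-Gallou\"et inequality \cite{BG}, applied on each piece, gives $\norm{\widetilde u}_{L^\infty}\lesssim\Lambda\sqrt{\log(1/\nu)}\lessapprox1$. Since $\abs U\le\Lambda$, the lemma follows. \qed

\end{document}
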